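# A tautological cycle that vanishes in cohomology but not in Chow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the tautological Chow ring of $\overline{\mathcal M}_{g,n}$ does not always inject into cohomology. The homologically trivial class $\mathsf Q$ on $\overline{\mathcal M}_{2,14}$ found by Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt is nonzero in Chow, while its exterior square is zero. Hence tautological Chow rings have no Künneth formula. We deduce that Pixton's conjecture fails on $\overline{\mathcal M}_{4,28}$, and for all but finitely many $(g,n)$ with $g\ge4$. The proof combines the product formula for $\mathbb Q$ with a higher Chow cycle whose regulator is a Dirichlet energy.

## 1. Introduction

All Chow groups have rational coefficients. Let $S_{g,n}$ be the strata algebra, let $R^*(\overline{\mathcal M}_{g,n})$ be its image in the Chow ring, and let $P_{g,n}\subset S_{g,n}$ be the ideal of Pixton's relations [Pi].

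Schmitt and van Zelm [SvZ] compute admissible cover cycles by restricting them to products of smaller moduli spaces and calculating modulo $P$. Some of their formulas are obtained only in cohomology. Such calculations raise three basic questions.

- **(I)** Is the cycle class map $R^*(\overline{\mathcal M}_{g,n})\to H^*(\overline{\mathcal M}_{g,n})$ injective?
- **(II)** Does $R^*(\overline{\mathcal M}_{g,n})\otimes R^*(\overline{\mathcal M}_{h,m})$ inject into the Chow ring of the product?
- **(III)** Is $P_{g,n}$ the ideal of all relations in Chow?

A positive answer to (I) is a folklore conjecture, and it would imply (II). A positive answer to (III) is Pixton's conjecture. See [Pa] for a survey.

**Previous results.** Statements (I) and (III) hold for $g\le1$ [Ke, Pe1]. Statement (I) holds in further small cases, including $g=2$, $n\le9$ [CL].

The recent paper [CKPPPS] constructs an explicit combination $\mathsf Q\in S^9_{2,14}$ of strata, all of whose vertices have genus $0$. It generates the $\mathfrak S_{14}$-representation $(2^7)$, vanishes in cohomology, and does not lie in $P_{2,14}$. So (I) or (III) fails for $(2,14)$. Whether $\mathsf Q$ vanishes in Chow is left open there as Question 1.5. The authors show that nonvanishing would follow from a conjecture of Harder. They also mention machine-generated crystalline arguments for nonvanishing, which they have not verified.

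Separately, the preprint [OAI] gives a counterexample to (III) with $g=10^{60}$ and $n=3\binom{10^{60}}3$.

**New results.** We answer (I) and (II) negatively and unconditionally.

**Theorem 1.** *Let $X=\overline{\mathcal M}_{2,14}$. There is a nonzero tensor $\tau\in R^*(X)\otimes R^*(X)$, of total degree $18$, whose exterior product vanishes in $CH^{18}(X\times X)$. In particular, $R^*(X)\to H^*(X)$ is not injective.*

The second assertion follows from the first by the Künneth formula in cohomology.

**Theorem 2.** *We have $\mathsf Q\ne0$ in $CH^9(X)$, and $\mathsf Q\times\mathsf Q=0$ in $CH^{18}(X\times X)$.*

By [CKPPPS, Theorem 1.7(ii)], the nonvanishing of $\mathsf Q$ implies that (I) fails whenever $g\ge2$ and $g+n\ge16$. In particular, it fails on $\overline{\mathcal M}_g$ for all $g\ge16$.

**Theorem 3.** *Pixton's conjecture fails on $\overline{\mathcal M}_{4,28}$ in codimension $19$. It fails whenever $g\ge4$ and $n\ge28$, and whenever $g\ge522$ and $n\ge0$.*

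Theorems 1 and 3 do not use [CKPPPS] or [OAI]. We do not prove Harder's conjecture, which concerns the extension class attached to $\mathsf Q$.

**The idea.** Let $a$ be a point of an elliptic curve $E$, and put $\xi=[a]-[0]$. The function $x-x(a)$ on the diagonal of $E\times E$ shows that $\xi\times\xi=0$. The integral of $\log|x-x(a)|$ is the archimedean part of a formula for the height of $a$, so the same function can show that $\xi\ne0$.

We construct an analogue of this function on $X\times X$. Its divisor is the exterior product of a tautological tensor $\tau$. If $\tau$ were zero, its logarithmic integral against the holomorphic forms of $X$ would equal $\log|t|$, where $t\in\mathbb Q^\times\otimes\mathbb Q$ is a unit at every prime. The integral would then vanish. But the integrand has constant sign.

## 2. Notation and quoted results

Chow groups of quotient Deligne–Mumford stacks are as in [EG]. Base change from $\mathbb Q$ to $\mathbb C$ is injective on them.

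Let $X^\circ=\mathcal M^{rt}_{2,14}\subset X$ be the preimage of $\mathcal M_2$, and let $Y=X\setminus X^\circ$. We have $\dim X=17$. Let $e\in\mathbb Q[\mathfrak S_{14}]$ be the central idempotent of the irreducible representation $\sigma=(2^7)$.

Let $\mathcal C^n$ be the $n$-th fibre power of the universal curve over $\mathcal M_2$. It carries diagonals $\Delta_I$ and relative canonical classes $K_i$.

### 2.1. Cohomology in genus two

Let $V$ be the local system with fibres $H^1(C)$. Let $V_{l,m}$ be the irreducible symplectic local system of highest weight $(l,m)$ and Hodge weight $l+m$.

The Leray spectral sequence of $X^\circ\to\mathcal M_2$ degenerates and respects mixed Hodge structures. Its coefficient systems $\mathcal R^q$ are sums of Tate twists of the $V_{l,m}$ with $l+m\le14$ and $l+m\equiv q \pmod 2$. The system $V_{7,7}$ occurs only in $V^{\otimes14}\subset\mathcal R^{14}$. Its multiplicity space is $\sigma$, because the geometric action of $\mathfrak S_{14}$ carries Koszul signs. The group $H^j(\mathcal M_2,V_{l,m})$ vanishes if $l+m$ is odd or $j>3$.

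We use the following results of Petersen.

- **(F1)** All even cohomology of $\overline{\mathcal M}_{2,n}$ is tautological for $n<20$. All monodromy-invariant classes on the fibres of $\mathcal M^{rt}_{2,n}\to\mathcal M_2$ are restrictions of tautological classes.
- **(F2)** $H^1(\mathcal M_2,V_{l,m})$ is $\mathbb Q(-3)$ for $(l,m)=(2,2)$ and is zero otherwise.
- **(F3)** $W_{17}H^3(\mathcal M_2,V_{7,7})$ is two-dimensional, of type $\{(17,0),(0,17)\}$.
- **(F4)** For $l+m\le14$, the group $\operatorname{Gr}^W_{l+m+4}H^3(\mathcal M_2,V_{l,m})$ is $\mathbb Q(-9)$ for $(l,m)=(7,7)$ and is zero otherwise.

Statement (F1) is in [Pe3, §3]. The others follow from the computation of $H^*_c(\mathcal A_2,V_{l,m})$ in [Pe2, Theorem 2.1], by the Gysin sequence for $D=\mathcal A_2\setminus\mathcal M_2=\operatorname{Sym}^2\mathcal M_{1,1}$, as follows.

For (F2), we have $H^1(\mathcal A_2,V_{l,m})=0$, and the Gysin map on $H^0(D,V_{l,m})$ has a kernel only for $(2,2)$ [Pe3].

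For (F3), the pure part on $\mathcal A_2$ is the Hodge structure of the weight $18$ cusp form, contributed by its Saito–Kurokawa lift. Also $H^1(D,V_{7,7})=0$.

For (F4), the classes on $\mathcal A_2$ require $l=m$. They correspond to eigenforms of weight $2l+4$ with vanishing central $L$-value, which first occur in weight $18$. The group $H^2(D,V_{l,m})$ has no pure part for $l+m<20$ [Pe3, §2]. We need (F4) only for Theorem 2.

Put $\omega_{ij}=\Delta_{ij}-\frac12K_i-\frac12K_j$. On a fibre this is the invariant class in $V\otimes V$. By Weyl's first fundamental theorem, every $\mathrm{Sp}_4$-endomorphism of $V^{\otimes n}$ is therefore induced by a relative correspondence on $\mathcal C^n$ that is a polynomial in the $\omega_{ij}$. We may take it to kill the other Künneth summands of the fibres.

### 2.2. Higher Chow cycles

A *chain* is a finite rational combination $\Xi=\sum n_i(W_i,f_i)$, where $W_i$ is an integral closed substack and $f_i$ is a nonzero rational function on it. Put $\operatorname{div}\Xi=\sum n_i\operatorname{div}f_i$. The chain is *closed* if this cycle is zero. The elements of Bloch's group $CH^r(W,1)$ are represented by closed chains with $\operatorname{codim}W_i=r-1$. We use two standard realizations [Be, Bl].

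**At infinity.** For $W$ smooth and proper and $\alpha$ a smooth form, put
$$\langle\Xi,\alpha\rangle=\sum n_i\int_{W_i}\log|f_i|\,\alpha .$$
With $dd^c=\frac i\pi\partial\bar\partial$, the Poincaré–Lelong formula reads
$$\langle\Xi,dd^c\beta\rangle=\int_{\operatorname{div}\Xi}\beta. \tag{1}$$
A closed chain of dimension $d$ thus defines a real functional on $H^{d,d}(W)$. This is its real regulator.

**At a prime $p$.** Let $W$ be the complement of a relative normal crossings divisor in a smooth proper stack over $\mathbb Z$. For $\ell\ne p$, define
$$\operatorname{res}_p:CH^r(W_{\mathbb Q},1)\to H^{2r-1}(W_{\mathbb Q_p^{nr}},\mathbb Q_\ell(r))\to H^{2r-2}(W_{\overline{\mathbb F}_p},\mathbb Q_\ell(r-1))\cong H^{2r-2}(W_{\mathbb C},\mathbb Q_\ell).$$
The three maps are the $\ell$-adic class, the Gysin residue and specialization. The definition also applies to $\mathcal C^n$, whose cohomology is a direct summand of that of $\mathcal M^{rt}_{2,n}$.

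Both realizations commute with pullback, proper pushforward and multiplication by cycles. On $CH^1(\operatorname{Spec}\mathbb Q,1)=\mathbb Q^\times\otimes\mathbb Q$ they are $\log|\cdot|$ and $\operatorname{ord}_p$.

Suppose that $W$ is smooth and proper over $\mathbb Z$, that $\Xi\in CH^r(W_{\mathbb Q},1)$, and that $\pi\in CH_{r-1}(W_{\mathbb Q})$. Then the pushforward $t\in\mathbb Q^\times\otimes\mathbb Q$ of $\Xi\cdot\pi$ satisfies
$$\log|t|=\langle\Xi,[\pi]\rangle,\qquad \operatorname{ord}_p t=\int_W\operatorname{res}_p(\Xi)\cup[\pi]. \tag{2}$$

## 3. The $(2^7)$-part of the boundary

In this section we work over $\mathbb C$, and $T$ is any smooth quotient Deligne–Mumford stack.

**Lemma 3.1.** *The group $CH^*(\mathcal M_{1,m}\times T)$ is spanned by pullbacks from $T$ and by classes that are alternating in some ten of the markings $2,\dots,m$.*

*Proof.* For $m\le10$, all classes are pulled back from $T$. Indeed, in this range $\mathcal M_{1,m}$ has Chow ring $\mathbb Q$ by a theorem of Belorousski, and it has the Chow–Künneth generation property; see [CL].

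In general, take the first marking as origin. Then $\mathcal M_{1,m}$ is open in the fibre power $\mathcal E^{m-1}$ of the universal elliptic curve. Let $\theta$ be the zero section and put $b_{ij}=\Delta_{ij}-\theta_i-\theta_j$.

Since $\operatorname{Pic}(\mathcal M_{1,1})$ is torsion, we have $\theta^2=0$. By the theorem of the cube, the pullback of $\theta$ under $\sum a_ix_i:\mathcal E^4\to\mathcal E$ is $\sum a_i^2\theta_i-\sum_{i<j}a_ia_jb_{ij}$. Squaring and taking the coefficient of $a_1a_2a_3a_4$ gives
$$b_{13}b_{24}+b_{14}b_{23}=-b_{12}b_{34}. \tag{3}$$

On each factor of $\mathcal E^{m-1}$, write the identity correspondence as $\theta_{\rm source}+\theta_{\rm target}+b$. Apply the product of these expressions to a class on $\mathcal E^{m-1}\times T$.

Terms involving some $\theta_{\rm target}$ vanish on $\mathcal M_{1,m}\times T$. Each other term is pulled back from $\mathcal E^I\times T$, where $I$ is the set of factors on which $b$ was applied. By (3), its symmetrization in $i,j\in I$ is divisible by $b_{ij}$, which vanishes on $\mathcal M_{1,m}$. Its restriction is therefore alternating in $I$. If $|I|\le9$, the restriction comes from $\mathcal M_{1,|I|+1}\times T$, and hence from $T$. ∎

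A *rational tail* of a stable graph is a genus $0$ subgraph attached to the rest by a single edge.

**Proposition 3.2.** *Let $Z$ be a finite disjoint union of spaces $\overline{\mathcal M}_\Gamma$ on which $\mathfrak S_{14}$ acts by relabelling legs. Suppose each $\Gamma$ has genus $2$, has $14$ legs, and has no genus $2$ vertex and no rational tail. Then $e\,CH^*(Z\times T)$ is spanned by products $\alpha\times\beta$ with $\alpha$ tautological. Moreover, $eH^*(Z)$ is tautological.*

*Proof.* The restriction of $\sigma$ to $\mathfrak S_k$ contains only partitions that fit inside $(2^7)$. So $e$ kills any vector that is

- (a) invariant under the permutations of three markings; or
- (b) alternating in eight markings; or
- (c) for distinct $i,j,k,l$, invariant under $(ij)$ and $(kl)$ and anti-invariant under $(ik)(jl)$.

These vectors generate the representations $(3)$, $(1^8)$ and $(3,1)$ respectively.

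For $3\le s\le5$, the $\mathfrak S_s$-module $CH^*(\overline{\mathcal M}_{0,s+1})$ is spanned by vectors of type (a). This is clear in degree zero and in top degree. For divisors, use the $\psi$-classes when $s=4$ and the boundary divisors when $s=5$. Finally, $CH^2(\overline{\mathcal M}_{0,6})\cong CH^1(\overline{\mathcal M}_{0,6})$ as representations.

Stratify $Z$ by dual graphs $\Gamma'$. By excision, $CH^*(Z\times T)$ is spanned by the pushforwards of any classes on the spaces $\overline{\mathcal M}_{\Gamma'}\times T$ whose restrictions span the groups $CH^*(\mathcal M_{\Gamma'}\times T)$.

Call a half-edge *free* if it is a leg or leads to a rational tail. A genus $1$ vertex of $\Gamma'$ has one or two half-edges that are not free. Take one of them as its first marking. The genus $0$ factors of $\mathcal M_{\Gamma'}$ are open in affine spaces. Apply Lemma 3.1 to each genus $1$ factor, and extend alternating classes to alternating classes by averaging. We are left with two kinds of classes on $\overline{\mathcal M}_{\Gamma'}\times T$:

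- pullbacks from $T$, whose pushforwards have the required form;
- classes alternating in nine free half-edges at one genus $1$ vertex.

We show that $e$ kills the pushforward of a class of the second kind. Suppose that $r$ of the nine half-edges lead to tails. If $r\le1$, then (b) applies. If $r\ge2$, each of these tails carries at most
$$14-(9-r)-2(r-1)=7-r\le5$$
markings. Push forward so that each of them becomes a single vertex. If one carries at least three markings, then (a) applies, by the second paragraph and the Künneth formula for $\overline{\mathcal M}_{0,s+1}$ [Ke]. Otherwise two of them carry exactly two markings each, and (c) applies.

For the last assertion, take $T=Z$. The correspondence $e$ is then a sum of products $\alpha\times\beta$, so its image in cohomology lies in the span of the tautological classes $\alpha$. ∎

Let $Z_1\to Y$ be the disjoint union of the gluing maps from $\overline{\mathcal M}_{1,16}$ and from the products $\overline{\mathcal M}_{1,I\cup\bullet}\times\overline{\mathcal M}_{1,I^c\cup\bullet}$, for $I\subset\{1,\dots,14\}$. It is finite and surjective, and Proposition 3.2 applies to $Z_1$.

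The kernel of $H^*(X)\to H^*(X^\circ)$ is the Gysin image of $H^*(Z_1)$ [De, 8.2.8]. Hence
$$eH^k(X)\xrightarrow{\ \sim\ }eW_kH^k(X^\circ)\qquad\text{for odd }k. \tag{4}$$
By duality, $eH^{\rm odd}(X)$ lies in the image of $H_c^*(X^\circ)$.

## 4. A higher Chow cycle with negative regulator

### 4.1. Construction

Let $o$ be one sixth of the Weierstrass divisor of $\mathcal C$. It is finite over $\mathcal M_2$ and represents $K/2$. Consider the cycles
$$\Delta_{123}-\Delta_{12}o_3-\Delta_{13}o_2-\Delta_{23}o_1+o_1o_2+o_1o_3+o_2o_3
\qquad\text{and}\qquad \Delta_{12}o_1-o_1o_2 .$$
They are rationally trivial on $\mathcal C^3$ and $\mathcal C^2$ respectively, by the genus $2$ relations $\omega_{12}\omega_{13}=o_1\omega_{23}$ and $o_1\omega_{12}=o_1^2=0$ [Ta]. The first is the modified diagonal of Gross and Schoen [GS].

Choose chains $\gamma$ and $\gamma'$, defined over $\mathbb Q$, with these two cycles as divisors. Let $\iota(x_1,x_2,x_3)=(x_1,x_2,x_3,x_3)$. With all products taken over $\mathcal M_2$, define a chain on $\mathcal C^4$ by
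$$\Theta=\iota_*\gamma+(\Delta_{12}-o_1-o_2)\times\gamma'_{34}+o_1\times\gamma_{234}+o_2\times\gamma_{134}.$$
Expanding gives
$$\operatorname{div}\Theta=\Delta_{1234}-\sum_{i<j}\Delta_{ij}\prod_{k\ne i,j}o_k+2\sum_{i<j<k}o_io_jo_k .$$
This cycle is $\mathfrak S_4$-invariant. Therefore
$$u_0=\Theta-(23)\Theta$$
is closed, and it defines an element of $CH^3(\mathcal C^4_{\mathbb Q},1)$.

Let $C$ be a smooth genus $2$ curve with diagonal $\delta:C\to C^2$. Let $L\subset H^1(C)\otimes H^1(C)$ be the space of classes $\alpha$ that are invariant under the involution exchanging the factors of $C^2$ and satisfy $\int_C\delta^*\alpha=0$. Then $L\cong V_{1,1}$ has Hodge numbers $(1,3,1)$. By the Hodge index theorem, the cup product is negative definite on $L^{1,1}_{\mathbb R}$.

The traceless part of $\operatorname{Sym}^2L\subset H^4(C^4)$ is a copy of $V_{2,2}$. Choose a relative correspondence $\Pi$ on $\mathcal C^4$, polynomial in the $\omega_{ij}$, that induces the orthogonal projector onto this copy on each fibre.

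Since $H^0(\mathcal M_2,V_{2,2})=0$, the correspondence $\Pi$ kills every Leray graded piece of $H^4(\mathcal C^4)$. After replacing $\Pi$ by a power, we may assume that it kills $H^4(\mathcal C^4)$. Put
$$u=\Pi u_0\in CH^3(\mathcal C^4_{\mathbb Q},1).$$
Then
$$\operatorname{res}_p(u)=\Pi\operatorname{res}_p(u_0)=0\qquad\text{for every prime }p. \tag{5}$$

### 4.2. The regulator

Let $z$ be a holomorphic $2$-form spanning $L^{2,0}$, normalized by $\int_{C^2}\bar z\wedge z=1$. Write $u_C$ for the restriction of $u$ to the fibre $C^4$, and put
$$\varphi(C)=\langle u_C,\bar z\boxtimes z\rangle .$$

**Proposition 4.1.** *The number $\varphi(C)$ is real and strictly negative for all $C$ in a dense Zariski open subset of $\mathcal M_2$.*

*Proof.* Take $C$ general, so that all the chains above restrict to the fibres over $C$, compatibly with divisors. Represent elements of $H^1(C)^{\otimes n}$ by sums of exterior products of harmonic $1$-forms.

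Let $\alpha,\beta\in H^1(C)^{\otimes2}$ satisfy $\int\delta^*\alpha=\int\delta^*\beta=0$. Write $\delta^*\beta=dd^ch_\beta$ with $h_\beta$ a smooth function on $C$. We claim that
$$\langle\Theta_C,\alpha\boxtimes\beta\rangle=\int_Ch_\beta\,\delta^*\alpha. \tag{6}$$

The form $\alpha\boxtimes\beta$ vanishes on any subvariety on which some coordinate is constant. So the terms of $\Theta$ with a factor $o_i$ contribute nothing. The term $\Delta_{12}\times\gamma'$ contributes a multiple of $\int\delta^*\alpha=0$. By (1), the remaining term is
$$\langle\gamma_C,\alpha\boxtimes dd^ch_\beta\rangle=\int_{\operatorname{div}\gamma_C}\alpha\boxtimes h_\beta=\int_Ch_\beta\,\delta^*\alpha-h_\beta(o)\int_C\delta^*\alpha .$$
This proves (6).

Write $E$ for the functional (6). It is invariant under $(12)$. It is defined on every copy of $V_{2,2}$ in $H^1(C)^{\otimes4}$, since all contractions kill such a copy.

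Choose a real basis $v_1,v_2,v_3$ of $L^{1,1}$ with $\int v_jv_k=-\delta_{jk}$. Then
$$\kappa:=\Pi(\bar z\boxtimes z)=\tfrac3{10}(\bar z\boxtimes z+z\boxtimes\bar z)+\tfrac15\sum_{k=1}^3v_k\boxtimes v_k .$$
The class $\kappa$ is invariant under $(12)$. Its symmetrization in the first three points is zero, because $V_{2,2}$ does not occur in $\bigwedge^3V\otimes V\cong V\otimes V$. Thus
$$\kappa+(23)\kappa+(12)(23)\kappa=0,$$
and so $E((23)\kappa)=-\frac12E(\kappa)$.

The projector $\Pi$ is self-adjoint on $H^*(C^4)$, and $\delta^*z=0$. Hence
$$\varphi(C)=E(\kappa)-E((23)\kappa)=\tfrac32E(\kappa)=-\tfrac3{10}\sum_{k=1}^3\int_Cdh_{v_k}\wedge d^ch_{v_k}.$$

Each integral is a nonnegative Dirichlet energy. To see that they are not all zero, take nonzero orthogonal holomorphic $1$-forms $\eta_1,\eta_2$. The symmetrization of $\eta_1\boxtimes\bar\eta_2$ lies in $L^{1,1}$, and it restricts on the diagonal to the nonzero form $\eta_1\wedge\bar\eta_2$. ∎

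Up to a constant, this sum of energies is the Kawazumi–Zhang invariant of $C$ [Ka, Zh]. We use only its sign.

## 5. Proof of Theorem 1

Let $X'=\overline{\mathcal M}_{2,28}$, with markings $1,\dots,14,1',\dots,14'$. Let $q:X'\to X\times X$ be the pair of forgetful maps, and put $X'^\circ=\mathcal M^{rt}_{2,28}$. Then $q$ maps $X'^\circ$ to $X^\circ\times X^\circ$, and it maps the complement of $X'^\circ$ to $Y\times Y$.

### 5.1. A projector

**Lemma 5.1.** *There is a cycle $\pi\in CH^{17}((X\times X)_{\mathbb Q})$ that acts on $H^*(X)$ as the orthogonal projector onto a nonzero $\mathfrak S_{14}$-stable Hodge substructure $\mathbb H\subset eH^{17}(X)$ of type $\{(17,0),(0,17)\}$. Its class comes from $H^{34}_c(X^\circ\times X^\circ)$.*

*Proof.* Choose a polynomial in the $\omega_{ij}$ that induces the orthogonal projector onto $V_{7,7}\otimes\sigma\subset V^{\otimes14}$. Pull it back to $X'^\circ$, extend it to $X'$, and push it forward by $q$. Average the result under transposition and under the diagonal action of $\mathfrak S_{14}$, and compose with $e$. This gives a self-adjoint equivariant correspondence $\pi_0$, defined over $\mathbb Q$.

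The correspondence $\pi_0$ also acts on $H^*(X^\circ)$, compatibly with restriction. On the Leray graded pieces it is the projector onto $H^*(\mathcal M_2,V_{7,7})\otimes\sigma$.

By (4), the eigenvalues of $\pi_0$ on $H^{\rm odd}(X)$ therefore lie in $\{0,1\}$. By (4) and (F2), its generalized $1$-eigenspace is
$$\mathbb H\cong W_{17}H^3(\mathcal M_2,V_{7,7})\otimes\sigma .$$
By (F3), this is nonzero and has the stated type.

A polynomial in $\pi_0$ acts on $H^{\rm odd}(X)$ as the orthogonal projector onto $\mathbb H$. By (F1), we can remove its Künneth components in $H^{\rm even}\otimes H^{\rm even}$ by subtracting products of tautological classes. This gives $\pi$.

Finally, $[\pi]\in\mathbb H\otimes\mathbb H$, and $\mathbb H$ comes from $H_c^{17}(X^\circ)$ by the remark after (4). ∎

### 5.2. The tensor

Pull $u$ back to $X'^\circ$ using the markings $(1,2,1',2')$. Multiply by the pullback of $\prod_{i=3}^{14}\Delta_{ii'}$ from $\mathcal C^{28}$. This gives $\tilde u\in CH^{15}(X'^\circ,1)$.

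Represent $\tilde u$ by a chain over $\mathbb Q$, take its closure in $X'$, and apply $(e\times e)q_*$. We obtain a chain $U$ of dimension $17$ on $X\times X$. Its divisor is supported on $Y\times Y$.

Apply Proposition 3.2 to $Z_1$, first with $T=Z_1$ and then with $T$ a point. Over $\mathbb C$ we obtain
$$\operatorname{div}U=\sum_s\alpha_s\times\beta_s\qquad\text{in }CH_{16}(Y\times Y), \tag{7}$$
where $\alpha_s$ and $\beta_s$ are combinations of decorated strata contained in $Y$ and are fixed by $e$. With $i:Y\to X$ the inclusion, define
$$\tau=\sum_si_*\alpha_s\otimes i_*\beta_s\in R^*(X)\otimes R^*(X).$$
The exterior product of $\tau$ is the class of $\operatorname{div}U$, which is zero in $CH^{18}(X\times X)$. It remains to prove that $\tau\ne0$.

### 5.3. Nonvanishing

Suppose that $\tau=0$. Let $N$ be the kernel of $i_*:CH_*(Y)\to CH_*(X)$. Then
$$\sum_s\alpha_s\otimes\beta_s\in N\otimes CH_*(Y)+CH_*(Y)\otimes N .$$
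By (7), $\operatorname{div}U$ is rationally trivial on $B=(X\times Y)\cup(Y\times X)$. This holds over $\mathbb C$, and hence over $\mathbb Q$.

Choose a chain $U'$ on $B$, defined over $\mathbb Q$, with $\operatorname{div}U'=\operatorname{div}U$. Then
$$\Xi=U-U'\in CH^{18}((X\times X)_{\mathbb Q},1).$$
Let $t\in\mathbb Q^\times\otimes\mathbb Q$ be the pushforward of $\Xi\cdot\pi$. We evaluate $t$ at every place using (2).

**Finite places.** The restriction of $\Xi$ to $X^\circ\times X^\circ$ is $(e\times e)q_*\tilde u$. By (5), $\operatorname{res}_p\Xi$ therefore restricts to zero on $X^\circ\times X^\circ$. Since $[\pi]$ comes from a compactly supported class on this open set, $\operatorname{ord}_pt=0$. This holds for every $p$, so
$$\log|t|=0. \tag{8}$$

**The infinite place.** Let $\chi\in\mathbb H^{17,0}$. It is a holomorphic form of top degree on $X$. Let $\chi^+$ be its $(12)$-invariant part. We claim that
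$$\langle\Xi,\bar\chi\boxtimes\chi\rangle=\int_{X^\circ}\varphi\cdot\bar\chi^+\wedge\chi^+, \tag{9}$$
where $\varphi$ is pulled back from $\mathcal M_2$.

The form $\chi$ pulls back to zero under any map with image in $Y$, because $\dim Y=16$. So $U'$ contributes nothing. Since $e\chi=\chi$, the left side of (9) is the pairing of the chain $\tilde u$ with $q^*(\bar\chi\boxtimes\chi)$. This integral converges absolutely, since the closure of the chain is compact.

Locally over $\mathcal M_2$, write $\chi=\eta\wedge\chi_C$. Here $\eta$ is a holomorphic $3$-form on the base, and $\chi_C$ is a holomorphic $14$-form on $C^{14}$. Components of the chain that do not dominate $\mathcal M_2$ contribute nothing. On the other components we integrate first along the fibres over $\mathcal M_2$.

For general $C$, the projection formula identifies the fibre integral with
$$\langle u_C\times\Delta_{C^{12}},\ \bar\chi_C\boxtimes\chi_C\rangle .$$
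Write $\chi_C=z\boxtimes\nu+\chi_C^-$, where $\nu$ is a holomorphic form on $C^{12}$ and $\chi_C^-$ is anti-invariant under $(12)$. The projector $\Pi$ kills all terms involving $\chi_C^-$ or its conjugate. The fibre integral is therefore
$$\varphi(C)\int_{C^{12}}\bar\nu\wedge\nu=\varphi(C)\int_{C^{14}}\bar\chi_C^+\wedge\chi_C^+ .$$
Fubini's theorem now gives (9).

Let $\chi_1,\dots,\chi_m$ be an orthonormal basis of $\mathbb H^{17,0}$. The class $[\pi]$ is represented by
$$c\sum_j\bar\chi_j\boxtimes\chi_j+\text{(complex conjugate)},$$
where $c$ is a nonzero constant for which $c\int_X\bar\chi_j\wedge\chi_j$ is real. The top-degree forms $c\,\bar\chi_j^+\wedge\chi_j^+$ are then real and all have the same sign. They are not all zero, because $\sigma$ has nonzero $(12)$-invariant vectors. By (2), (9) and Proposition 4.1,
$$\log|t|=2\sum_j\int_{X^\circ}\varphi\cdot c\,\bar\chi_j^+\wedge\chi_j^+\ne0 .$$
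This contradicts (8). Hence $\tau\ne0$, and Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

We use the following properties of Pixton's relations.

- **(P1)** They hold in cohomology [PPZ] and in Chow [Ja].
- **(P2)** They form ideals that are closed under pushforward and pullback by gluing and forgetful maps [Pi, Proposition 1]. For example, pullback to a separating boundary divisor maps $P$ into $P\otimes S+S\otimes P$.
- **(P3)** They give all cohomological relations for $g\le1$ [Ke, Pe1], and all those in $S^3_{2,4}$ [Pi, §4].

Let $S^Y\subset S_{2,14}$ be the span of the decorated graphs with no genus $2$ vertex. It has a class map $\operatorname{cl}:S^Y\to H_*(Y)$. Let $\mathcal K\subset eS^Y$ be the subspace of elements that vanish in $H^*(X)$.

**Lemma 6.1.** *The representation $\mathcal K/(\mathcal K\cap P)$ is zero or isomorphic to $\sigma$.*

*Proof.* We first show that if $\alpha\in eS^Y$ and $\operatorname{cl}\alpha=0$, then $\alpha\in P$.

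Let $Z_2=Z_1\times_XZ_1$. It is a disjoint union of spaces $\overline{\mathcal M}_\Gamma$ [GP, Appendix], and Proposition 3.2 applies to it. The sequence
$$H_*(Z_2)\to H_*(Z_1)\to H_*(Y)$$
is exact, where the first map is the difference of the two pushforwards [De, 8.2.5].

Lift $\alpha$ to an element of the strata algebra of $Z_1$ fixed by $e$. Its class comes from $eH_*(Z_2)$, which is tautological. We may therefore change the lift, without changing $\alpha$, so that it is a cohomological relation on $Z_1$. By (P3), the Künneth formula and (P2), we get $\alpha\in P$.

Now let $\alpha\in\mathcal K$ have codimension $k$. By localization and strictness of the weight filtration, $\operatorname{cl}\alpha=\partial b$ for some $b\in W_{2k}H^{2k-1}(X^\circ)$. The boundary map $\partial$ kills $W_{2k-1}$. By (F2) and (F4), the Leray graded pieces of $\operatorname{Gr}^W_{2k}H^{2k-1}(X^\circ)$ consist of

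- copies of $H^1(\mathcal M_2,V_{2,2})$;
- one copy of $\sigma$, coming from $V_{7,7}$, when $k=9$.

It suffices to show that the pieces of the first kind are spanned by classes $b$ with $\partial b\in\operatorname{cl}(P\cap S^Y)$.

Choose $b_0\in W_6H^5(\mathcal M^{rt}_{2,4})$ representing a generator of one copy of $H^1(\mathcal M_2,V_{2,2})$. Its boundary has lowest weight. It therefore comes from the normalizations of the boundary divisors, all of whose cohomology is tautological. Thus $\partial b_0=\operatorname{cl}r$, where $r\in S^3_{2,4}$ is a cohomological relation with no genus $2$ vertex. By (P3), $r\in P$.

Let $p_1$ and $p_2$ be the forgetful maps from $\overline{\mathcal M}_{2,18}$ to $X$ and $\overline{\mathcal M}_{2,4}$. By (F1), every map of local systems $V_{2,2}\to\mathcal R^{2k-2}$ is induced by a tautological class $\vartheta$ on $\overline{\mathcal M}_{2,18}$. So the pieces in question are spanned by the classes $b=p_{1*}(\vartheta\cdot p_2^*b_0)$. For these,
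$$\partial b=\operatorname{cl}\big(p_{1*}(\vartheta\cdot p_2^*r)\big)\in\operatorname{cl}(P\cap S^Y)$$
by (P2). ∎

By [CKPPPS, Theorems 1.2 and 1.3], $\mathsf Q\in\mathcal K\setminus P$. Lemma 6.1 and (P1) show that the image $\overline{\mathcal K}$ of $\mathcal K$ in $CH^*(X)$ is generated by $\mathsf Q$ as a representation. It is zero or isomorphic to $\sigma$.

We claim that $\tau\in\overline{\mathcal K}\otimes\overline{\mathcal K}$. By construction, both factors of $\tau$ lie in the image of $eS^Y$. Write
$$\tau=\sum_j a_j\otimes b_j+\tau',$$
where the $a_j$ are linearly independent in cohomology and $\tau'\in\overline{\mathcal K}\otimes R^*(X)$. By (F1), there are cycles dual to the $a_j$ under the intersection pairing. The exterior product of $\tau$ is the zero correspondence, and applying it to these cycles gives $b_j=0$. The same argument applies to the second factor, which proves the claim.

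Since $\tau\ne0$, we have $\overline{\mathcal K}\ne0$. Hence $\mathsf Q\ne0$ in Chow.

The $\mathfrak S_{14}\times\mathfrak S_{14}$-module $\overline{\mathcal K}\otimes\overline{\mathcal K}\cong\sigma\boxtimes\sigma$ is irreducible. The kernel of the exterior product on it is a submodule containing $\tau$, so it is the whole module. In particular, $\mathsf Q\times\mathsf Q=0$. ∎

## 7. Proof of Theorem 3

We use the formula for the pullback of one stratum to another as a sum over generic common degenerations [GP, Appendix; SvZ, §2].

**Step 1: the space $\overline{\mathcal M}_{4,28}$.** Lift $\tau$ to $\tilde\tau\in S_{2,14}\otimes S_{2,14}$ of total degree $18$. Let $f:\overline{\mathcal M}_{2,15}\to X$ forget the last marking. Let
$$\xi:\overline{\mathcal M}_{2,15}\times\overline{\mathcal M}_{2,15}\to\overline{\mathcal M}_{4,28}$$
glue the two last markings. By Theorem 1, the element
$$\alpha=\xi_*(f\times f)^*\tilde\tau\in S^{19}_{4,28}$$
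vanishes in Chow.

A stable graph has at most one edge of the type defined by $\xi$, since the part between two such edges would be unstable. Hence
$$\xi^*\alpha=-(\psi\otimes1+1\otimes\psi)\,(f\times f)^*\tilde\tau,\qquad\psi=\psi_{15}.$$
If $\alpha\in P$, then (P1) and (P2) make this zero in $R^*(\overline{\mathcal M}_{2,15})\otimes R^*(\overline{\mathcal M}_{2,15})$. Multiply by $\psi\otimes1$ and apply $f_*\otimes f_*$. Since $f_*1=0$ and $f_*\psi=16$, we get $-256\,\tau=0$. This is a contradiction, so $\alpha\notin P$.

**Step 2: increasing $n$ and $g$.** Let $\beta\in S_{g,n}\setminus P$ vanish in Chow, and let $f$ forget an additional marking. Then $f^*\beta$ vanishes in Chow. It lies outside $P$, because $f_*(\psi_{n+1}f^*\beta)=(2g-2+n)\beta$.

For $n\ge2$, let $\xi$ glue $\overline{\mathcal M}_{1,2}$ at the last marking. An edge of this type is again unique, so
$$\xi^*\xi_*(\beta\otimes1)=-\psi\beta\otimes1-\beta\otimes\psi .$$
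Integrating the second factor against $\psi$ gives $-\beta/24$. Thus $\xi_*(\beta\otimes1)\in S_{g+1,n}$ is a Chow relation outside $P$. This covers all $g\ge4$ and $n\ge28$.

**Step 3: removing the markings.** Since $5+6+\dots+32=518$, any $g\ge522$ can be written as $4+\sum_{i=1}^{28}h_i$ with $h_1>\dots>h_{28}\ge5$. Let $\xi$ attach a tail $\overline{\mathcal M}_{h_i,1}$ at the $i$-th marking of $\overline{\mathcal M}_{4,28}$, for every $i$. Then
$$\beta=\xi_*(\alpha\otimes1\otimes\dots\otimes1)\in S_{g,0}$$
vanishes in Chow.

Pull $\beta$ back by $\xi$, and integrate the $i$-th tail factor over a fibre of $\mathcal M_{h_i,1}\to\mathcal M_{h_i}$. By (P1) and (P2), this operation maps $P_{g,0}$ into $P_{4,28}$.

These fibres avoid the boundary. So in any contributing common degeneration, the $i$-th tail over which we integrate remains a single vertex $w_i$ of genus $h_i$. Since $h_i>4$, the vertex $w_i$ lies in one of the tails of $\beta$. Comparing genera in the order $i=1,2,\dots$ shows that it lies in the $i$-th tail. By stability, it is that whole tail.

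Only the self-intersection term therefore contributes, and the result is $\alpha\prod_i(2-2h_i)$, which is not in $P$. Hence $\beta\notin P$. The first part of Step 2 then gives every $n\ge0$. ∎

**Remark.** Step 1 uses only that $P$ consists of Chow relations and that gluing pullback maps $P$ into $P\otimes S+S\otimes P$. So no system of relations with these two properties is complete. In particular, Pixton's conjecture cannot be repaired by enlarging $P$ while keeping them.

## References

[Be] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985).

[Bl] S. Bloch, *Algebraic cycles and higher K-theory*, Adv. Math. 61 (1986); *Algebraic cycles and the Beilinson conjectures*, Contemp. Math. 58 (1986).

[CKPPPS] S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton, J. Schmitt, *A new tautological relation on $\overline{\mathcal M}_{2,14}$ in cohomology*, arXiv:2611.17536.

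[CL] S. Canning, H. Larson, *On the Chow and cohomology rings of moduli spaces of stable curves*, arXiv:2208.02357.

[De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[EG] D. Edidin, W. Graham, *Equivariant intersection theory*, Invent. Math. 131 (1998).

[GP] T. Graber, R. Pandharipande, *Constructions of nontautological classes on moduli spaces of curves*, Michigan Math. J. 51 (2003).

[GS] B. Gross, C. Schoen, *The modified diagonal cycle on the triple product of a pointed curve*, Ann. Inst. Fourier 45 (1995).

[Ja] F. Janda, *Relations on $\overline M_{g,n}$ via equivariant Gromov–Witten theory of $\mathbb P^1$*, Algebr. Geom. 4 (2017).

[Ka] N. Kawazumi, *Johnson's homomorphisms and the Arakelov–Green function*, arXiv:0801.4218.

[Ke] S. Keel, *Intersection theory of moduli space of stable n-pointed curves of genus zero*, Trans. Amer. Math. Soc. 330 (1992).

[OAI] OpenAI, *A high-arity counterexample to Pixton completeness in Chow*, preprint, September 2026, github.com/openai/math.

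[Pa] R. Pandharipande, *A calculus for the moduli space of curves*, arXiv:1603.05151.

[PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).

[Pe1] D. Petersen, *The structure of the tautological ring in genus one*, Duke Math. J. 163 (2014).

[Pe2] D. Petersen, *Cohomology of local systems on the moduli of principally polarized abelian surfaces*, Pacific J. Math. 275 (2015).

[Pe3] D. Petersen, *Tautological rings of spaces of pointed genus two curves of compact type*, Compos. Math. 152 (2016).

[Pi] A. Pixton, *Conjectural relations in the tautological ring of $\overline{\mathcal M}_{g,n}$*, arXiv:1207.1918.

[SvZ] J. Schmitt, J. van Zelm, *Intersections of loci of admissible covers with tautological classes*, arXiv:1808.05817.

[Ta] M. Tavakol, *The tautological ring of the moduli space $M_{2,n}^{rt}$*, Int. Math. Res. Not. (2014).

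[Zh] S.-W. Zhang, *Gross–Schoen cycles and dualising sheaves*, Invent. Math. 179 (2010).
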